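# The log-normal law for Hamilton cycles and factors holds down to the threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the logarithm of the number of Hamilton cycles in $G(n,p)$ is asymptotically normal all the way down to the Hamiltonicity threshold. We prove the same for $F$-factors, for every strictly 1-balanced graph or hypergraph $F$. Near the threshold and at the hitting time, we count $F$-factors precisely enough to prove a conjecture of Morris and Riordan, with the sharp constant. This includes the hitting time theorem for every strictly 1-balanced $F$. Finally, we show that the number of triangle factors in $G(n,m)$ becomes concentrated at $m=n^{5/3}$, as Gao guessed.

## 1. Introduction

### Previous results

Janson [10] proved that the numbers of Hamilton cycles and of perfect matchings in $G(n,p)$ are asymptotically log-normal for $p=\Omega(n^{-1/2})$. Gao [6] called this behaviour the *log-normal paradigm*. She established it for triangle factors with $p$ bounded away from $0$, and remarked that $p\ge n^{-1/16}$ suffices. She asked which other spanning subgraphs follow it, and guessed that $m=n^{5/3}$ is the critical point for concentration of the number of triangle factors in $G(n,m)$.

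Near the thresholds, only much coarser estimates have been available.

- Glebov and Krivelevich [7] counted Hamilton cycles up to a factor $e^{o(n)}$.
- Johansson, Kahn and Vu [13] counted $F$-factors up to $e^{O(n)}$, for strictly 1-balanced $F$.
- Kahn [14] counted hypergraph perfect matchings at the hitting time up to $e^{o(n)}$.
- Morris and Riordan [18] counted $K_r$-factors just above the sharp threshold up to $e^{o(n/\log n)}$. They conjectured the order of the next term.

The hitting time theorem for $F$-factors is known for single edges [14], cliques [9] and "nice" $F$ [3]. For general strictly 1-balanced $F$, the sharp threshold was found in [2], extending [8, 21].

### New results

**Theorem 1.** Let $\Phi$ be the number of Hamilton cycles in $G(n,p)$, where $np-\log n-\log\log n\to\infty$ and $\limsup p<1$. Put $\sigma^2=2(1-p)/p$. There are constants $a_n=\log\mathbb E\Phi-(\frac12+o(1))\sigma^2$ such that
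$$(\log\Phi-a_n)/\sigma\xrightarrow{d}N(0,1).$$

Now fix a $k$-uniform hypergraph $F$, where $k\ge2$, with vertex set $[r]$ and $s\ge1$ edges. Assume that $F$ is *strictly 1-balanced*: $e(F')/(v(F')-1)<s/(r-1)$ for each proper subgraph $F'$ with at least two vertices. Cliques, cycles and single hyperedges are examples.

Let $r\mid n$, and let $G$ be the binomial random $k$-graph on $[n]$ with edge probability $p$. Let $\Phi$ count its $F$-factors and $X$ its copies of $F$. Put $\mu=\mathbb EX$ and $d=r\mu/n$, the expected number of copies at a vertex. Call $G$ *covered* if every vertex lies in a copy of $F$. The threshold for being covered is $d=\log n$.

**Theorem 2.** Suppose $d-\log n\to\infty$ and $\limsup p<1$. Put $\sigma^2=\operatorname{Var}X/d^2$. There are constants $a_n=\log\mathbb E\Phi-(\frac12+o(1))\sigma^2$ such that
$$\log\Phi=a_n+\frac{X-\mu}{d}+o_{\mathbb P}(\sigma)\qquad\text{and}\qquad\frac{\log\Phi-a_n}{\sigma}\xrightarrow{d}N(0,1).$$

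For triangles, $\sigma^2\sim 2(1-p)/p+2/(3np^3)$.

Give the $k$-sets independent uniform labels in $[0,1]$. Let $G_p$ consist of those with label at most $p$, and let $\tau$ be the first $p$ for which $G_p$ is covered. Set
$$H(p)=\log\mathbb E\Phi-\frac{n}{2rd}-\Big(\frac14+\frac1{6r}\Big)\frac n{d^2}.$$

**Theorem 3.**

(a) If $d\le n^{o(1)}$, then with high probability (w.h.p.) either $G$ is not covered or $\log\Phi=H(p)+o(n/d^2)$.

(b) W.h.p. $G_\tau$ has an $F$-factor, and $\log\Phi(G_\tau)=H(\tau)+o(n/\log^2n)$.

Let $\Sigma(n,m)$ be the expected number of perfect matchings in a uniformly random $r$-graph with $m$ edges. Take $F$ to be $K_r$ or a single $r$-edge, and $m=\lfloor\mu\rfloor$. For $d\to\infty$, expanding the falling factorial $(m)_{n/r}$ gives
$$\log\Sigma(n,m)=\log\mathbb E\Phi-\frac n{2rd}-\frac n{6rd^2}+O(1+n/d^3).$$
Theorem 3 therefore gives, w.h.p., both for $d\le n^{o(1)}$ and at the hitting time,
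$$\Phi=\Sigma(n,m)\exp\Big(-(1+o(1))\frac{n^3}{4r^2m^2}\Big)\mathbf 1[\Phi>0].$$
This proves [18, Conjecture 1.3], which predicts a factor $e^{-\Theta(n^3/m^2)}$, together with its hitting time and hypergraph versions.

The constants $a_n$ in Theorems 1 and 2 are the means of regularised log-counts. We do not give a closed formula for them up to $o(\sigma)$. Theorem 3 shows that, for factors, the centring $\log\mathbb E\Phi-\sigma^2/2$ of [6, 10] is not accurate to $o(\sigma)$ near the threshold.

**Theorem 4.** Let $\Phi$ count the triangle factors of $G(n,m)$, where $3\mid n$. Put $p=m/\binom n2$. Suppose $\binom{n-1}2p^3-\log n\to\infty$ and $p\le n^{-\varepsilon}$ for some fixed $\varepsilon>0$. Then, for suitable constants $b_n$,
$$\frac{\log\Phi-b_n}{\sqrt{n^5/(12m^3)}}\xrightarrow{d}N(0,1).$$
In this range, $\Phi/\operatorname{median}(\Phi)\to1$ in probability if and only if $m/n^{5/3}\to\infty$.

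Gao phrased her guess in terms of $\mathbb E\Phi^2/(\mathbb E\Phi)^2$. By Theorem 4 and Chebyshev's inequality, this ratio stays away from $1$ when $m=O(n^{5/3})$. The range $m\gg n^{5/3}$ is that of Riordan's second moment argument [20].

### Method

We replace $\Phi$ by a partition function $Z$ that allows defects at a tiny weight. Then $\log Z$ is always finite and has polylogarithmic Lipschitz constant, so it suffices to control the influence of most edges. The Efron–Stein inequality reduces $\log Z$ to a subgraph count. A separate argument shows that defects do not occur.

Tracking a count under edge deletion, and resampling the edges at a vertex, come from [13]. Deducing near-uniform marginals from entropy and transferring them to non-edges is an idea of Kahn [14], recently used for loose Hamilton cycles in [16]. We do not use any existence theorem for factors.

## 2. Tools

Throughout, $\eta=\exp(-\log^6n)$ and $(1-o(1))\log n\le d\le n^{O(1)}$. In Section 3, $d=np$.

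We write *w.o.p.* for "with probability $1-n^{-\omega(1)}$". An event is *rare* if its probability is at most $e^{-\Omega(d)}+n^{-\omega(1)}$. This bound is always $d^{-\omega(1)}$, which absorbs powers of $d$ and of $\log n$. It is $n^{-\omega(1)}$ when $d/\log n\to\infty$.

Our estimates hold for every admissible sequence $p(n)$, so they are uniform in $p$. Passing to subsequences, we may assume that either $d=O(\log n)$ or $d/\log n\to\infty$.

For $e\in G$, put $\partial_e\varphi=\varphi(G)-\varphi(G-e)$. The Efron–Stein inequality and Russo's formula give
$$\operatorname{Var}\varphi\le\mathcal E(\varphi):=\mathbb E\sum_{e\in G}(\partial_e\varphi)^2,\qquad p\frac{\mathrm d}{\mathrm dp}\mathbb E\varphi=\mathbb E\sum_{e\in G}\partial_e\varphi.\tag{1}$$

We also use the inequalities of Azuma, Harris and Janson [12]. For the last, let $Y$ count the members of a family of edge sets that are present. Let $\Delta$ be the sum, over ordered pairs of intersecting members, of the probability that both are present. Equal pairs are included, and $\Delta'$ is the same sum without them. Then
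$$\mathbb P(Y\le\mathbb EY-t)\le e^{-t^2/2\Delta},\qquad\mathbb P(Y=0)\le e^{-\mathbb EY+\Delta'}.$$

The next lemma rests on the random-order counting argument of Radhakrishnan, Cuckler–Kahn and Luria [19, 4, 17]. Write $u(M)$ for the number of vertices not covered by a matching $M$.

**Lemma 5.** Fix $r\ge2$, $t\ge1$ and $\delta>0$. There is $\varepsilon>0$ such that the following holds for large $n$. Let $\mathcal H$ be an $r$-uniform multihypergraph with $n$ vertices and $(1+o(1))nd/r$ edges, in which each pair of vertices lies in $o(d)$ edges. Give each matching a weight $0\le w(M)\le e^{-u(M)\log^2n}$. Suppose the total weight $Z$ satisfies
$$\log Z\ge\frac nr\log\frac d{e^{r-1}}-\varepsilon n.$$
Choose $M$ with probability $w(M)/Z$, and put $\xi_C=\mathbb P(C\in M)$. Then:

1. $\mathbb Eu(M)=o(n)$;
2. $\sum_{C\in\mathcal H}|\xi_C-1/d|\le\delta n$;
3. all but a $\delta$-fraction of the $t$-tuples of edges are contained in $M$ with probability at least $(1-\delta)d^{-t}$.

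*Proof.* There are $e^{O(n\log n)}$ matchings. Hence those with $u(M)>n/\sqrt{\log n}$ have total weight $o(e^{-n})$. This gives part 1.

Take any $q:\mathcal H\to[1,e]$, and put $Q=\sum_Cq(C)$ and $q(M)=\prod_{C\in M}q(C)$. Fix a set of $n'=(1-o(1))n$ vertices. Let $Z_q$ be the sum of $q(M)$ over its perfect matchings, and assume $Z_q>0$.

Process these vertices in decreasing order of independent uniform labels. At each uncovered vertex $v$, select an edge through $v$ among the uncovered vertices, with probability $q(C)/Q_v$. Here $Q_v$ is the total $q$-weight of such edges. This outputs a given perfect matching $M$ with probability $q(M)/\prod_vQ_v$, the product being over the first vertices of its edges. These probabilities sum to at most $1$. So Jensen's inequality gives
$$\log Z_q\le\mathbb E\sum_{v\text{ first}}\log Q_v,$$
where $M$ now has law $q(M)/Z_q$ and is independent of the labels.

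Fix $M$. A vertex $v$ with label $x$ is first in its edge with probability $x^{r-1}$. Given this, an edge through $v$ that meets $r$ distinct edges of $M$ is available with probability $x^{r(r-1)}$. Only $o(nd)$ edges contain two vertices of one edge of $M$. By concavity,
$$\log Z_q\le n'\int_0^1x^{r-1}\log\Big(x^{r(r-1)}\frac{rQ}{n'}+o(d)\Big)\mathrm dx\le\frac nr\log\frac{rQ}{ne^{r-1}}+o(n).$$

Sum over the $e^{o(n)}$ sets of at most $n/\sqrt{\log n}$ uncovered vertices. Under the law $w/Z$, we get
$$\sum_C\xi_C\log q(C)\le\log\mathbb Eq(M)\le\frac nr\log\frac{rQ}{nd}+(\varepsilon+o(1))n.$$
Take $q=e^\theta$ on $\mathcal A=\{C:\xi_C>1/d\}$ and $q=1$ elsewhere, with $\theta=\sqrt\varepsilon$. The right side is at most $(\theta+\theta^2)|\mathcal A|/d+(\varepsilon+o(1))n$. Thus $\sum_{\mathcal A}(\xi_C-1/d)\le(2\sqrt\varepsilon+o(1))n$. Part 1 gives $\sum_C(\xi_C-1/d)=o(n)$, and part 2 follows.

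If $\xi_C\ge1/(2d)$, restricting $w$ to matchings containing $C$ preserves the hypotheses with $2\varepsilon$ in place of $\varepsilon$. Applying part 2 successively $t$ times, with a smaller $\delta$, gives part 3. ∎

## 3. Hamilton cycles: proof of Theorem 1

Give a subgraph of $K_n$ the weight $\operatorname{wt}=\eta^j$, where $j$ is its number of edges outside $G$. Let $Z$ be the total weight of the Hamilton cycles of $K_n$. Let $w(x,y)$ be the total weight of the Hamilton paths from $x$ to $y$.

Choose a cycle with probability proportional to its weight. Let $\xi_e$ be the probability that it contains $e$, and let $\langle j\rangle$ be the mean of $j$. For $xy\in G$ we have $\xi_{xy}=w(x,y)/Z$. Steps 1–4 do not need $\limsup p<1$.

**Step 1: w.h.p. $\Phi=(1-n^{-\omega(1)})Z$.**

Since $\sum_e\xi_e=n$, we have $\mathbb E[\xi_e\mid e\in G]=O(1/d)$. In $G+xy$, we have $\xi_{xy}\ge w(x,y)/(Z(G)+w(x,y))$. Hence w.h.p. only $o(n^2)$ pairs satisfy $w(x,y)>Z$.

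Write $N(S)$ for the external neighbourhood of $S$. It is standard that w.h.p. $|N(S)|\ge2|S|$ whenever $|S|\le\log^4n$; see [1, Chapter 8] or [5, Chapter 6].

Also, w.h.p. $|N(S)|\ge3|S|$ whenever $\log^4n\le|S|\le n/10$. By monotonicity it suffices to check this at $d=\log n$. The failure probability for sets of size $i$ is at most
$$\binom ni\sum_{h<3i}\binom nh(ip)^h(1-p)^{i(n-4i)}\le\Big(\frac{C\log^3n\cdot n^{4i/n}}{i}\Big)^i,$$
and the base is uniformly $o(1)$.

We now use Pósa rotations. Take any Hamilton path $P$ of $K_n$ and fix one end. A rotation adds an edge of $G$ from the free end to a vertex $b$, and deletes the path edge at $b$ on the side of the free end. It does not decrease the weight. Let $S_t$ be the set of free ends reachable in at most $t$ rotations.

Each edge deleted in the first $t$ rotations meets $S_t$. Thus, if $b\in N(S_t)$ has no $P$-neighbour in $S_t$, its path edges are intact, and a rotation at $b$ puts one of its $P$-neighbours in $S_{t+1}$. So every vertex of $N(S_t)$ has a $P$-neighbour in $S_{t+1}$. The original free end has only one $P$-neighbour, so
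$$|N(S_t)|\le2|S_{t+1}|-1.$$
Therefore $|S_t|\ge n/10$ after $O(\log^4n)$ rotations.

Repeating this at the other end reaches $n^2/100$ ordered pairs of ends. One of them has $w(x,y)\le Z$. Each path is reached in this way from at most $e^{O(\log^5n)}$ paths. Consequently
$$Z-\Phi\le\eta\sum_{x,y}w(x,y)\le\eta\,e^{O(\log^5n)}Z.$$

**Step 2: coarse estimates.**

Changing the edges at one vertex changes $\log Z$ by at most $2\log^6n$. By Azuma's inequality, $\log Z$ is w.o.p. within $n^{2/3}$ of its mean. In our range, Glebov and Krivelevich [7, Theorem 1] proved that w.h.p. $\Phi=n!\,p^n(1-o(1))^n$. Hence w.o.p.
$$\log Z\ge n\log(d/e)-o(n).$$

Define $Z'$ with $2\eta$ in place of $\eta$. Step 1 and the concentration bound also apply to $Z'$. So the means of $\log Z'$ and $\log Z$ differ by $O(n^{2/3})$. Jensen's inequality gives $2^{\langle j\rangle}\le Z'/Z$, and therefore $\mathbb E\langle j\rangle=O(n^{2/3})$.

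**Step 3: most pairs can be used in a path.**

Fix distinct $x,y,a,b$, and put $W=[n]\setminus\{x,y\}$. Let $P_{ab}$ be the total weight of the Hamilton paths on $W$ from $a$ to $b$. Let $\zeta(u,v)$ be the total weight of those in which $v$ immediately follows $u$, with $uv$ treated as an edge of $G$.

*Claim.* For fixed $\beta\in(0,1)$, it is rare that more than $\beta n^2$ ordered pairs satisfy
$$\zeta(u,v)<(1-\beta)P_{ab}/d.\tag{2}$$

Every Hamilton cycle differs in $O(1)$ edges from a path counted by $P_{ab}$. So, by Step 2, w.o.p. $\log P_{ab}\ge n\log(d/e)-o(n)$ and $e(G[W])\sim nd/2$. Call this event $\mathcal A$.

The arcs of a path that are edges of $G$ form a matching in the bipartite double cover of $G[W]$. If the path has $j$ non-edges, this matching misses $2(j+1)$ vertices and arises from at most $n^j$ paths. After multiplying all weights by $n\eta$, Lemma 5 applies with $r=2$. Thus, on $\mathcal A$, all but $o(nd)$ arcs of $G[W]$ have $\zeta\ge(1-\beta/2)P_{ab}/d$.

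Mark each edge of $G[W]$ independently with probability $\theta/n$, where $\theta=\beta^2/100$. Let $G_1$ be the graph of unmarked edges, and define $\zeta_1\le\zeta$ using $G_1$. Let $Y$ count the marked arcs with $\zeta_1<(1-\beta)P_{ab}/d$.

Given $G$ and that $uv$ is marked, the expectation of $\zeta(u,v)-\zeta_1(u,v)$ is at most $\theta\zeta(u,v)$. So $\zeta_1(u,v)<(1-\beta/2)\zeta(u,v)$ has probability at most $2\theta/\beta$. On $\mathcal A$, this gives $\mathbb E[Y\mid G]\le(2\theta/\beta+o(1))\theta d$. Hence $Y\le\beta\theta d/20$ with conditional probability at least $1/2$.

Let $B$ consist of the $\lfloor\beta n^2/2\rfloor$ ordered non-edges of $G_1$ with smallest $\zeta_1$, if there are that many. Given $G_1$, its non-edges are marked edges of $G$ independently, each with probability at least $p\theta/n$. So the probability that $B$ exists and contains fewer than $\beta\theta d/10$ marked arcs is $e^{-\Omega(d)}$.

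If $\mathcal A$ holds and more than $\beta n^2$ pairs satisfy (2), then $B$ exists and each of its marked arcs is counted by $Y$. Comparing the last two paragraphs proves the claim.

**Step 4: an upper bound on marginals.**

Say that $(a,b)$ *fails* if fewer than $(1-2\beta)d^2$ pairs $(u,v)$ violating (2) have $u,v\notin\{a,b\}$ and $yu,xv\in G$. By the claim and Janson's inequality, with $\Delta=O(d^3)$, failure is rare. It is independent of the edges $xa,yb,xy$.

Turn the path $a\cdots uv\cdots b$ into the cycle $xa\cdots uyb\cdots vx$. Over all $a,b,u,v$, each cycle arises at most twice. Hence
$$2Z\ge(1-3\beta)\,d\sum_{(a,b)\text{ not failing}}\operatorname{wt}(xa)\operatorname{wt}(yb)P_{ab}.$$
The same sum over all $(a,b)$ equals $w(x,y)$.

If $d/\log n\to\infty$, then w.o.p. no pair fails for any $x,y$. So $w(x,y)\le2Z/((1-3\beta)d)$ for all $x,y$, and $\langle j\rangle\le\eta n^2$.

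If $d=O(\log n)$, the expected number of failing $(a,b)$ with $xa,yb\in G$ is $d^{-\omega(1)}$. If there are none and $xy\in G$, then $\xi_{xy}\le2/((1-3\beta)d)+\xi'_{xy}$. Here $\xi'_e$ is the probability that the cycle contains $e$ and an adjacent non-edge. By Step 2, $\mathbb E\sum_e\xi'_e\le2\mathbb E\langle j\rangle=O(n^{2/3})$.

In both cases, for every fixed $\delta>0$,
$$\mathbb E\,\#\{e\in G:\xi_e>(2+\delta)/d\}+\mathbb E\langle j\rangle\le nd^{-\omega(1)}.\tag{3}$$

**Step 5: conclusion.**

We have $\sum_{e\in G}\xi_e=n-\langle j\rangle$. So (3) gives $\mathbb E\sum_{e\in G}\xi_e^2\le(2+o(1))n/d$. Expanding the square,
$$\mathbb E\sum_{e\in G}(\xi_e-2/d)^2=o(n/d).$$
Also $\partial_e\log Z=-\log(1-(1-\eta)\xi_e)\le\log^6n$. The edges counted in (3) are therefore negligible in both sums in (1). For the other edges, $\partial_e\log Z=\xi_e+(\frac12+o(1))\xi_e^2+O(\eta)$. Thus
$$\operatorname{Var}\Big(\log Z-\frac{2e(G)}d\Big)=o(1/p),\qquad p\frac{\mathrm d}{\mathrm dp}\mathbb E\log Z=n+\frac{1+o(1)}p.$$

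The variable $2e(G)/d$ is asymptotically normal with variance $\sim\sigma^2$. With Step 1, this proves the limit law for $a_n=\mathbb E\log Z$. Integrating the second identity from $p$ to $1$, where $Z=\Phi$, gives the estimate for $a_n$. ∎

## 4. Factors: an upper bound on marginals

From now on a *copy* is a copy of $F$, and $\alpha=|\operatorname{Aut}F|$. A *packing* is a set of vertex-disjoint copies. Define
$$Z(W)=\sum_{\text{packings }M\text{ of }G[W]}\eta^{u(M)},\qquad Z=Z([n]),\qquad Z^U=Z([n]\setminus U).$$
All sets called $W$ omit only a bounded number of vertices.

Choose a packing of $G$ with probability proportional to its weight, and write $\langle\cdot\rangle$ for the mean. A copy $C\subseteq G$ is used with probability $\xi_C=Z^{V(C)}/Z$. Put $\xi_e=\sum_{C\ni e}\xi_C$, and let $X_e$ count the copies containing $e$. Then $\partial_e\log Z=-\log(1-\xi_e)$. Set
$$f(p)=\mathbb E\log Z,\qquad g(p)=\log\mathbb E\Phi=\frac nr\log\frac d{e^{r-1}}+O(\log n).$$

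Splitting according to how a vertex $y$ is covered gives
$$\eta Z(W-y)\le Z(W)\le(\eta+r!\,n^{r-1}\eta^{1-r})Z(W-y).$$
So deleting a vertex, or changing its edges, changes $\log Z$ by $O(\log^6n)$. By Azuma's inequality, w.o.p.
$$|\log Z(W)-f(p)|\le n^{2/3}\quad\text{for all }W.\tag{4}$$

### 4.1 Small subgraphs

A *pattern* $J$ is a $k$-graph on $[\ell]$, with $1\le\ell\le r^4$, that is a disjoint union of induced subgraphs of $F$. Put $\nu_J=n^{\ell-1}p^{e(J)}$. Then $d=(1+O(1/n))r\nu_F/\alpha$. By strict 1-balance, there is $c=c(F)\in(0,1)$ such that
$$\nu_{F[B]}\ge n^c\quad\text{whenever }2\le|B|<r.$$
In particular $\nu_J\ge1$ for every pattern.

We repeatedly use the following count. Fix a bounded vertex set $Q$ and a nonempty $B\subseteq V(J)$. Consider the injections that map exactly $B$ into $Q$ and whose edges not inside $Q$ are present. Their expected number is
$$O(\nu_J/\nu_{J[B]}).\tag{5}$$

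Let $\Lambda$ be the maximum of $\nu_F/\nu_{F[B]}$ over sets $B$ spanning an edge. Then $1\le\Lambda=O(1+dn^{-c})$. Counting pairs of copies that share an edge gives
$$V:=d^{-2}\,\mathbb E\sum_eX_e^2\asymp\mu\Lambda/d^2=O(n/d+n^{1-c}).\tag{6}$$

For $j\in V(J)$, let $A(W,J,j)$ be the set of embeddings of $J-j$ in $G[W]$. A vertex $y\notin W$ *completes* such an embedding if adding $j\mapsto y$ gives an embedding of $J$. Given $G[W]$, this has probability $\pi=p^{\deg_Jj}$. Let $\Delta(W,J,j)$ be Janson's parameter $\Delta$ for the number of completed embeddings, conditional on $G[W]$.

Put $D=\min(d,\log^2n)$. Call $W$ *regular* if the following hold, for a suitable constant $C_F$.

- **(R1)** Each pattern $J$ has $(1\pm n^{-1/3})n\nu_J$ embeddings in $G[W]$.
- **(R2)** Each pair of vertices lies in at most $d/\sqrt D$ copies in $G[W]$.
- **(R3)** $\Delta(W,J,j)\le C_F\nu_J^2/D$ for all $J$ and $j$.

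**Lemma 6.** W.o.p. every $W$ is regular.

*Proof.* There are polynomially many $W$, so fix one. Let $q$ be an arbitrarily large constant.

(R1) The $2q$-th central moment involves only tuples in which each embedding meets another. Such a tuple can be ordered so that at least $q$ embeddings meet an earlier one. By (5), the moment is $O((n\nu_J)^{2q}n^{-q})$. So w.o.p. the relative error is at most $n^{-1/2+\kappa}$, for any fixed $\kappa>0$.

(R2) Consider sequences of $q$ copies through a given pair, each containing a vertex outside the pair and the earlier copies. By (5), their expected number is $O((dn^{-c})^q)$. If (R2) fails at this pair, there are at least $(d/2\sqrt D)^q$ of them. Apply Markov's inequality.

(R3) By (R1), we may assume that $J$ is an induced subgraph of $F$ and $\deg_Jj\ge1$. Then $\nu_J=\Omega(D)$. Pairs of embeddings with the same vertex set contribute $O(\nu_J)$, by (R1).

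Expand the $q$-th moment of the remaining contribution, one pair at a time. Each pair carries its own factors of $p$ for its edges at $y$. A pair disjoint within $W$ from the earlier pairs contributes $O(\nu_J^2n^{-c})$, by (5). Otherwise, one member meets the earlier pairs in a nonempty set $B\subseteq V(J)-j$. That member contributes $O(\nu_J/(n\nu_{J[B]}))=O(\nu_J/n)$, and the other contributes $O(\nu_J)$. The moment is thus $O((\nu_J^2n^{-c})^q)$, and Markov's inequality applies. ∎

Suppose $W$ is regular and $A'\subseteq A(W,J,j)$ is determined by $G[W]$. For fixed $\gamma>0$, Janson's inequality gives
$$\mathbb P\big(y\text{ completes fewer than }\pi|A'|-\gamma\nu_J\text{ members of }A'\ \big|\ G[W]\big)\le e^{-\Omega(D)}.\tag{7}$$

### 4.2 From copies to other patterns

Fix $\gamma>0$ and $y\in W$. For $z\in A(W-y,J,j)$, the value $Z(W-y-z)$ is determined by $G[W-y]$. Consider all sets $A'$ of the form
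$$\{z:Z(W-y-z)<a\}\qquad\text{or}\qquad\{z:Z(W-y-z)\ge a\},$$
over all $J,j,a$. Call $y$ *fair in $W$* if it completes at least $\pi|A'|-\gamma\nu_J$ members of each of them. Call $W$ *fair* if at most $\gamma n$ of its vertices are unfair.

**Lemma 7.**

(a) Given $G[W-y]$, with $W-y$ regular, the event that $y$ is unfair in $W$ is decreasing and has probability $e^{-\Omega(D)}$.

(b) For each $\delta>0$ there are $\gamma,\varepsilon>0$ with the following property. Suppose $W$ is regular and fair, and $\log Z(W)\ge g-2\varepsilon n$. Then, for each pattern $J$ with $r\mid\ell$, at most $\delta n\nu_J$ embeddings $z$ of $J$ in $G[W]$ satisfy
$$Z(W-z)<(1-\delta)d^{-\ell/r}Z(W).\tag{8}$$

*Proof.* (a) The event is clearly decreasing. For each $J$ and $j$, the sets $A'$ form two chains, and $\pi|A'|\le2\nu_J$. In each chain, for each integer $i\le4/\gamma$, test the smallest set with $\pi|A'|\ge i\gamma\nu_J/2$, if there is one. Applying (7) with $\gamma/2$ to these boundedly many sets suffices.

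(b) Let $\beta(J)$ be the number of embeddings satisfying (8), divided by $n\nu_J$. Obtain the pattern $J'$ from $J$ by deleting the edges at $j$. Its embeddings with $j\mapsto y$ correspond to the members of $A(W-y,J,j)$.

Summing over fair $y$ gives $\beta(J)\ge\beta(J')-3\gamma$. The same inequality holds for the embeddings violating (8). By (R1),
$$|\beta(J)-\beta(J')|\le3\gamma+o(1).$$
Every pattern becomes edgeless after $\ell$ such steps. So $\beta(J)\le\beta(J_0)+6\ell\gamma+o(1)$, where $J_0$ consists of $\ell/r$ disjoint copies of $F$. Finally, $\beta(J_0)\le\delta/2$ for small $\varepsilon$, by Lemma 5(3) applied to the copies in $G[W]$. ∎

### 4.3 The bound

**Proposition 8.** We have $f(p)\ge g(p)-o(n)$. For every fixed $\delta>0$ and every $r$-set $U$, the event
$$Z^U>(1+\delta)Z/d\tag{9}$$
is rare. It remains rare given that any specified edges inside $U$ are present.

*Proof.* The last assertion follows from the preceding one, because (9) is decreasing in the edges inside $U$.

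We first show that (9) is rare *provided* $f(p)\ge g(p)-\varepsilon n$, for a suitable $\varepsilon=\varepsilon(\delta)$. Take $\gamma,\varepsilon$ from Lemma 7(b), applied with a small $\delta'$. Let $U=\{x_1,\dots,x_r\}$ and $W=[n]\setminus U$. By (4), Lemma 6, Lemma 7(a) and Markov's inequality, it is rare for $W$ to violate the hypotheses of Lemma 7(b). Condition on a $G[W]$ satisfying them.

For $v\in[r]^r$, consider the embeddings $T=(T_1,\dots,T_r)$ of the pattern $\bigsqcup_i(F-v_i)$ in $G[W]$. Count those that violate (8) and for which each $x_i$ completes $T_i$. The mean is at least $(1-\delta'-o(1))\nu_F^r$. Writing $\Delta_i=\Delta(W,F,v_i)$, Janson's parameter is at most
$$\sum_i\Delta_i\prod_{i'\ne i}(\Delta_{i'}+4\nu_F^2)=O(\nu_F^{2r}/D).$$
So it is rare for the count to be below $(1-2\delta')\nu_F^r$.

Each tuple of disjoint copies through $x_1,\dots,x_r$ arises from $\alpha^r$ pairs $(v,T)$. Outside a rare event, therefore,
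$$Z\ge(1-2\delta')(r\nu_F/\alpha)^r(1-\delta')d^{-(r-1)}Z(W)\ge(1-4\delta')\,d\,Z^U.$$
This proves the provisional statement.

Now let $\varepsilon=\varepsilon(1)$, and suppose $f(p)\ge g(p)-\varepsilon n$. Call $e\in G$ *exceptional* if it lies in a copy with $\xi_C>2/d$, or if $[n]$ is not regular. The expected number of exceptional edges is $nd^{-\omega(1)}$, and each has $\partial_e\log Z=O(\log^6n)$. Every other edge has $\xi_e\le2X_e/d=o(1)$, by (R2). Since $\sum_e\xi_e=s(n-\langle u\rangle)/r$ and $pg'=sn/r$, (1) gives
$$p(f-g)'=\mathbb E\sum_{e\in G}\big(-\log(1-\xi_e)-\xi_e\big)-\frac sr\mathbb E\langle u\rangle.\tag{10}$$
By (6), this is at most $O(n/d+n^{1-c})$. Integrating this bound against $\mathrm dp/p$ over the whole admissible range gives $o(n)$.

We have $f(1)\ge g(1)$. By continuity, $f-g$ can never reach $-\varepsilon n$ as $p$ decreases from $1$. So the derivative bound holds throughout, and $f\ge g-o(n)$. The proviso therefore holds for every $\delta$. ∎

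The probability that a random packing leaves all of an $r$-set $U$ uncovered is $\eta^rZ^U/Z\le1$. Proposition 8 thus gives $\mathbb E\langle\binom ur\rangle\le n^rd^{-\omega(1)}$. Since $r\mid u$, we have $\binom ur\ge(u/r)^r$, and so
$$\mathbb E\langle u\rangle\le nd^{-\omega(1)}.\tag{11}$$
Also, by (4) and Lemma 5, w.o.p. the following hold in every $G[W]$:
$$\sum_C|\xi_C-1/d|=o(n),\qquad\langle u\rangle=o(n).\tag{12}$$

## 5. From packings to factors

**Proposition 9.** Outside an event of probability $O(n^{-3/4})$, if $G$ is covered then $\Phi=(1-n^{-\omega(1)})Z$. If $d/\log n\to\infty$, the excluded event has probability $n^{-\omega(1)}$.

*Proof.* Since $Z-\Phi\le\eta^r\sum_{|U|=r}Z^U$, it suffices to show that $Z^U\le n^{O(1)}Z$ for all $r$-sets $U$. If $d/\log n\to\infty$, this follows from Proposition 8 and a union bound. So assume $d=O(\log n)$, and put $K=r^3+1$.

**Step 1.** *Fix $\delta>0$ and $W_0$. With probability $1-O(n^{-K})$, each pattern $J$ with $r\mid\ell$ has at most $\delta n\nu_J$ embeddings $z$ in $G[W_0]$ with $Z(W_0-z)<Z(W_0)/n$.*

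Take $\gamma$ from Lemma 7(b) for $\delta/2$, and let $t$ be a large constant. We may assume (4), (12) and regularity for all the sets below.

Suppose $W$ is unfair. By (12), the sum of $\xi_C$ over pairs $(y,C)$ with $y\in V(C)$ unfair is at least $(\gamma-o(1))n$. Pairs with $\xi_C\notin[1/(2d),2/d]$ contribute $o(n)$. So at least $\gamma nd/3$ of these pairs satisfy $Z(W-C)\ge Z(W)/(2d)$.

Starting from $W_0$, repeatedly choose such a pair and delete its copy. If no choices reach a fair set within $t$ steps, there are at least $(\gamma nd/3)^t$ sequences $(y_i,C_i)_{i\le t}$ for which, with $W_i=W_{i-1}-C_i$, all the following events hold:
$$B_i=\{C_i\subseteq G,\ \ W_{i-1}-y_i\text{ is regular},\ \ y_i\text{ is unfair in }W_{i-1}\}.$$

For a fixed sequence, $B_{i+1},\dots,B_t$ are determined by $G[W_i]$. Lemma 7(a) and Harris's inequality, applied to the edges at $y_i$, give $\mathbb P(B_i\mid G[W_i])\le p^se^{-\Omega(d)}$. So the expected number of such sequences is at most $(nd\,e^{-\Omega(d)})^t$. For large $t$, Markov's inequality shows that a fair set is reachable with probability $1-O(n^{-K})$.

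Let $W_i$ be such a set. By Lemma 7(b), all but $\delta n\nu_J/2$ embeddings $z$ in $G[W_i]$ satisfy
$$Z(W_0-z)\ge Z(W_i-z)\ge(1-\delta/2)d^{-\ell/r}(2d)^{-t}Z(W_0)\ge Z(W_0)/n.$$
By (R1), only $o(n\nu_J)$ embeddings in $G[W_0]$ are not in $G[W_i]$. This proves Step 1.

Call a vertex *rich* if it lies in at least $d/100$ copies that are otherwise pairwise disjoint. Otherwise call it *poor*.

**Step 2.** *With probability $1-O(1/n)$, every set $U$ of rich vertices with $r\mid|U|$ and $|U|\le r^3$ satisfies $Z^U\le nZ$.*

Put $h=\lceil d/(200r)\rceil$, and choose a constant $\theta\in(0,1)$ with $(e\theta\nu_F/h)^h\le n^{-K}$. Fix $U=\{x_1,\dots,x_q\}$ and $v\in[r]^q$. Put $W=[n]\setminus U$ and $N_i=n^{r-1}p^{e(F-v_i)}$. Condition on a $G[W]$ satisfying Step 1 with $\delta<\theta^q$.

Call an embedding $T=(T_1,\dots,T_q)$ of $\bigsqcup_i(F-v_i)$ *bad* if $Z(W-T)<Z(W)/n$. Call an initial segment $(T_1,\dots,T_i)$ *dangerous* if it has at least $\theta^{q-i}N_{i+1}\cdots N_q$ bad extensions. The empty segment is not dangerous. If $(T_1,\dots,T_{i-1})$ is not dangerous, at most $\theta N_i$ choices of $T_i$ make it so.

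Reveal the edges between $x_i$ and $W$, for $i=1,\dots,q$ in turn. At stage $i$, choose a $T_i$ that is disjoint from the earlier choices, completed by $x_i$, and not dangerous. Stop if there is none. At each stage, the probability that $x_i$ completes $h$ pairwise disjoint dangerous choices is at most $(\theta\nu_F)^h/h!\le n^{-K}$. By a union bound, we may assume that this never happens, and that Step 1 holds, for all $U$ and $v$.

If $x_i$ is rich, then for some $v_i$ it completes at least $d/(100r)$ disjoint embeddings of $F-v_i$. At least $h$ of these avoid $U$ and the earlier choices. So for this $v$ the procedure ends with a completed $T$ that is not bad. Then $Z\ge Z(W-T)\ge Z^U/n$.

**Step 3.** *With probability $1-O(n^{-3/4})$, no union of two intersecting copies, possibly equal, contains two poor vertices.*

By (5), the expected number of pairs of distinct copies that share an edge, the first containing a given vertex, is
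$$O(d(dn^{-c}+p))=n^{-\Omega(1)}\qquad\text{whenever }d=n^{o(1)}.\tag{13}$$
Let $R$ be a set of $O(\log n)$ vertices with $i\in\{1,2\}$ designated roots. Janson's inequality gives
$$\mathbb P(\text{no copy meets }R\text{ in exactly one vertex, that vertex being a root})\le e^{-id+o(1)}.\tag{14}$$
This event is independent of the edges inside $R$.

The expected number of pairs of intersecting copies is $O(nd^2)$. Fix such a pair, with vertex set $Q$, and distinct $x,x'\in Q$. Consider the copies meeting $Q$ in exactly $\{x\}$ or $\{x'\}$, and take a maximal family of them that are disjoint outside $Q$. If $x$ and $x'$ are both poor, it has fewer than $d/50$ members. Summing over the possible families, as in Spencer [22], and using (14), this has probability at most
$$\sum_{i\le d/50}\frac{(2d)^i}{i!}e^{-2d+o(1)}\le(100e)^{d/50}e^{-2d+o(1)}\le e^{-1.88d}.$$
Since $nd^2e^{-1.88d}=O(n^{-3/4})$, Step 3 follows.

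**Step 4.** Assume that $G$ is covered and that the conclusions of Steps 2 and 3 hold. Let $U$ be any $r$-set. Choose a copy through each poor vertex of $U$. By Step 3 these copies are disjoint. Let $R$ be their vertex set.

Split $Z^U$ according to the copies of the packing that meet $R\setminus U$. This gives $n^{O(1)}$ terms $\eta^bZ^{U'}$. Here $U'$ consists of $U$, $R$ and those copies, and $b$ counts the uncovered vertices of $R\setminus U$.

Put $U''=U'\setminus R$. Since $R$ is a disjoint union of copies, $Z^{U'}\le Z^{U''}$. By Step 3, every vertex of $U''$ is rich. Also $|U''|\le r^3$ and $|U''|\equiv b\pmod r$. Delete $(b\bmod r)$ vertices from $U''$ to obtain $U'''$. By Step 2,
$$\eta^bZ^{U''}\le Z^{U'''}\le nZ.$$
Hence $Z^U\le n^{O(1)}Z$. ∎

## 6. Proof of Theorem 2

The estimates up to (16) hold for all $p\le1$ with $d\ge(1-o(1))\log n$. Exceptional edges contribute $nd^{-\omega(1)}=o(V)$ to each sum below, so we omit them.

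Put $Y_C=\sum_{e\in C}X_e$ and $\epsilon_C=\min(1,|d\xi_C-1|)$. By (5), $\mathbb E\sum_CY_C^2=O(\mu\Lambda^2)$. By (12), $\mathbb E\sum_C\epsilon_C=o(\mu)$. For a non-exceptional edge,
$$(\xi_e-X_e/d)^2\le d^{-2}X_e\sum_{C\ni e}\epsilon_C.$$
The expected sum of these terms is at most $d^{-2}\mathbb E\sum_CY_C\epsilon_C$. This is $o(V)$, by Cauchy–Schwarz and (6). Non-exceptional edges also have $\xi_e\le2X_e/d=o(1)$. Therefore
$$\mathcal E(\log Z-X/d)=o(V),\tag{15}$$
and, by (10) and (11),
$$p(f-g)'=(\tfrac12+o(1))V.\tag{16}$$

Suppose now that $\limsup p<1$. Then $\operatorname{Var}X\asymp\mu\Lambda$, so $\sigma^2\asymp V$. By (1) and (15),
$$\log Z=f(p)+(X-\mu)/d+o_{\mathbb P}(\sigma).$$
If $d-\log n\to\infty$, then $G$ is covered w.h.p., by (14) and monotonicity. Proposition 9 lets us replace $Z$ by $\Phi$.

The $j$-th cumulant of $X$ is a sum over $j$-tuples of copies connected by shared edges. By (5), it is $O(\mu\Lambda^{j-1})$. Since $\Lambda/\mu\to0$, the normalised cumulants of order at least three tend to zero. So $X$ is asymptotically normal.

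It remains to estimate $a_n=f(p)$. Let $I$ be the number of common edges of two independent uniform copies in the complete $k$-graph. Then
$$\sigma^2=(n/r)^2\,\mathbb E(p^{-I}-1),\qquad V=(n/r)^2\,\mathbb E(Ip^{-I})=-p(\sigma^2)'.$$
Also $0\le f(1)-g(1)\le n\log(1+\eta)$. Integrating (16) gives $f=g-(\frac12+o(1))\sigma^2$. ∎

## 7. The second-order term and the hitting time

### 7.1 Exchanging one vertex

Fix an $(r-1)$-set $Y$ and two further vertices $x,y$. Put $W=[n]\setminus(Y\cup\{x,y\})$. Let $\mathcal T$ be the disjoint union of the sets $A(W,F,j)$ over $j\in[r]$. For $v\in\{x,y\}$, let $I_v(T)$ indicate that $v$ completes $T$.

**Lemma 10.** There are weights $\chi(T)\in[0,1]$, depending only on $G[W]$ and the vertex set of $T$, with the following property. Put
$$S_v=\alpha^{-1}\sum_{T\in\mathcal T}\chi(T)I_v(T),\qquad b=\mathbb E[S_x\mid G[W]]=\mathbb E[S_y\mid G[W]].$$
With probability $1-d^{-\omega(1)}$, we have $b\sim d$, $S_x,S_y\ge d/2$, and
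$$Z^{Y+x}/Z^{Y+y}=(1\pm d^{-\omega(1)})\,S_y/S_x.$$

*Proof.* Let $\delta\to0$ so slowly that (9) still has probability $d^{-\omega(1)}$. Let $\zeta$ be a conditional median of $Z(W+v)$ given $G[W]$. It can be taken the same for $v=x$ and $v=y$. Put
$$a=(1+\delta)\zeta/d,\qquad\chi(T)=\min(1,Z(W-T)/a).$$

If $Z(W-T)>a$, then with conditional probability at least $1/2$ we have $Z(W-T)>(1+\delta)Z(W+v)/d$. Apply Proposition 8 to $G[W+v]$, whose order is divisible by $r$. It shows that $Z(W-T)>a$ has probability $d^{-\omega(1)}$, given the edges of $T$. Hence, with probability $1-d^{-\omega(1)}$, no completed $T$ satisfies this inequality. In that case
$$Z(W+v)=\eta Z(W)+aS_v.$$
By (11) and symmetry, $\eta Z(W)/Z(W+v)$ has mean $d^{-\omega(1)}$. So, with probability $1-d^{-\omega(1)}$,
$$Z(W+v)=(1\pm d^{-\omega(1)})aS_v.\tag{17}$$
Since $Z^{Y+x}=Z(W+y)$ and $Z^{Y+y}=Z(W+x)$, this gives the formula for the ratio.

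Outside an event of probability $d^{-\omega(1)}$, the set $W$ is regular and (17) has conditional probability $1-o(1)$. By (R3), the conditional variance of $S_v$ is then $o(d^2)$. Thus $\zeta=a(b+o(d))$, which gives $b\sim d$.

Consequently the $T$ with $\chi(T)\ge3/4$ carry a $1-o(1)$ fraction of the total completion probability. Applying (7) to them gives $S_v\ge d/2$. ∎

### 7.2 Proof of Theorem 3(a)

If $d\le\log n-\log\log n$, then w.h.p. $G$ is not covered; see Section 7.3. So assume $(1-o(1))\log n\le d\le n^{o(1)}$. Then $\Lambda=O(1)$.

Let $d_v$ count the copies containing $v$, and put $L_v=(d_v-d)/d$. By (13), $\operatorname{Var}d_v\sim d$. Since $\sum_vd_v=rX$ and $\operatorname{Var}X=O(\mu)$, distinct degrees have covariance $O(d/n)$. The fourth cumulant of $d_v$ is $O(d)$, by (5), so $\mathbb EL_v^4=O(d^{-2})$.

Write $A\approx B$ if $A-B$, restricted to some event of probability $1-d^{-\omega(1)}$, has $L^2$ norm $o(d^{-1/2})$.

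In the setting of Lemma 10, let $d_v^*=\alpha^{-1}\sum_TI_v(T)$. We use three facts.

- $d_v-d_v^*$ counts copies through $v$ and one of $r$ other fixed vertices. By symmetry, its second moment is $O(d^2/n)$.
- W.o.p. $\mathbb E[d_v^*\mid G[W]]=(1+O(n^{-1/3}))d$, by (R1).
- The conditional variance of $d_v^*-S_v$ has expectation at most $\mathbb E(d_v^*-S_v)+o(1)=o(d)$, by (13) and $b\sim d$.

Together they show that $S_v-b-(d_v-d)$ has $L^2$ norm $o(\sqrt d)$. Hence $S_v/b\approx1+L_v$. Since $d_v\ge S_v\ge d/2$ on the good event and $\mathbb EL_v^4=O(d^{-2})$, we get $\log(S_v/b)\approx L_v$. Applying Lemma 10 $r$ times, for disjoint $r$-sets $U,U'$ we obtain
$$\log\frac{Z^U}{Z^{U'}}\approx L:=\sum_{v\in U'}L_v-\sum_{v\in U}L_v,\qquad\mathbb EL^2\sim\frac{2r}d,\qquad\mathbb EL^4=O(d^{-2}).\tag{18}$$

Let $C,C'$ be potential copies on $U,U'$, and put $G^+=G\cup C\cup C'$. Apply (13) and Proposition 8 to $(G-U)\cup C'$. With probability $1-d^{-\omega(1)}$, the copy $C'$ shares no edge with another copy there and has marginal at most $2/d$. In that case $Z^U(G^+)=(1+O(1/d))Z^U(G)$. The same holds for $U'$.

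Thus in $G^+$ we have $\log(\xi_C/\xi_{C'})\approx L$. Also $\xi_C,\xi_{C'}\le3/d$ with probability $1-d^{-\omega(1)}$. By (12) and symmetry over disjoint pairs of copies, $d\xi_C$ and $d\xi_{C'}$ tend to $1$ in probability. Now $\xi_C-\xi_{C'}=\xi^*\log(\xi_C/\xi_{C'})$ for some $\xi^*$ between the two marginals. So (18) gives
$$\mathbb E\big[(\xi_C-\xi_{C'})^2\mid C,C'\subseteq G\big]\sim2r/d^3.$$

Intersecting pairs of copies number $O(nd^2)$ in expectation, which is negligible. Summing over all ordered pairs,
$$\mathbb E\Big[X\sum_C\xi_C^2-\Big(\sum_C\xi_C\Big)^2\Big]\sim r\mu^2/d^3.$$
By (R1) and (11), this gives the first estimate below. The second follows from (12) and Proposition 8.
$$\mathbb E\sum_C\xi_C^2=\frac n{rd}+(1+o(1))\frac n{d^2},\qquad\mathbb E\sum_C\xi_C^3\sim\frac n{rd^2}.$$

By (13), only $n^{1-\Omega(1)}$ copies share an edge with another copy, in expectation. Every other copy $C$ has $s$ edges with $\xi_e=\xi_C$. Expanding the logarithm in (10) now gives
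$$p(f-g)'=s\Big(\frac n{2rd}+\Big(\frac12+\frac1{3r}+o(1)\Big)\frac n{d^2}\Big).$$

The expected degree is proportional to $p^s$. Integrate this identity as the degree runs from $d$ to $d^3$. By (16) and (6), larger degrees contribute $O(n/d^3+n^{1-c}\log n)$. Therefore $f(p)=H(p)+o(n/d^2)$.

By (4) and Proposition 9, part (a) follows. Its failure probability is $O(n^{-3/4})$ when $d\ge(1-o(1))\log n$. ∎

### 7.3 Proof of Theorem 3(b)

Define $p_\pm$ by $d(p_\pm)=\log n\pm\log\log n$. In this range, (14) and Harris's inequality show that a given vertex lies in no copy with probability $e^{-d+o(1)}$. For two given vertices, the probability is at most $e^{-2d+o(1)}$. The first and second moment methods give $p_-<\tau\le p_+$ w.h.p.

Call $e\in G$ *critical* if $G$ is covered but $G-e$ is not. Let $\operatorname{cr}(G)$ count the critical edges. Call a vertex *fragile* if it does not lie in two edge-disjoint copies in $G_{p_-}$. By (14), a vertex is fragile with probability at most $(1+d)e^{-d+o(1)}$, where $d=d(p_-)$. So there are $O(\log^2n)$ fragile vertices in expectation.

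If $\tau>p_-$, each critical edge of $G_\tau$ lies in every copy through some fragile vertex. Each vertex accounts for at most $s$ such edges. Hence w.h.p. $\operatorname{cr}(G_\tau)\le\log^3n$.

Summing over the edge that arrives at time $\tau$ gives, for any measurable set $\mathcal B$ of pairs $(p,G)$,
$$\mathbb P((\tau,G_\tau)\in\mathcal B)=\int_0^1\mathbb E\big[\operatorname{cr}(G_p)\mathbf 1_{\mathcal B}(p,G_p)\big]\frac{\mathrm dp}p.$$
Let $\mathcal B$ consist of the pairs with $p_-\le p\le p_+$ and $\operatorname{cr}(G)\le\log^3n$ for which the conclusion of part (a) fails. The integral is $O(n^{-3/4}\log^3n)$. This proves (b). ∎

## 8. Triangle factors in $G(n,m)$: proof of Theorem 4

Let $F=K_3$ and $\varphi=\log Z-X/d$. Note that $\mu/d^2\sim n^5/(12m^3)$. We first show that, in $G(n,p)$,
$$\mathcal E(\varphi)=o(\mu/d^2).\tag{19}$$

If $p\le n^{-1/2}$, then $\Lambda=O(1)$, and (19) is (15).

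Suppose $p>n^{-1/2}$. Put $\kappa=\varepsilon/5$ and $\rho=n^\kappa(np)^{-1/2}$. Since $d$ is now polynomially large, Lemma 10 holds w.o.p. for all $Y,x,y$.

Given $G[W]$, the variable $S_v$ is a quadratic polynomial in the edges at $v$, with coefficients in $[0,1]$. W.o.p. its mean is $O(d)$, and its first and second partial derivatives have means $O(np^2)$. The Kim–Vu polynomial concentration inequality [15] gives, w.o.p.,
$$|S_v-b|=O\big(\sqrt{d\cdot np^2}\,\log^4n\big)=O(\rho d).$$

Any two triples are linked by at most three exchanges. So all the values $Z^U$ with $|U|=3$ agree up to a factor $1+O(\rho)$. W.o.p. we also have $\sum_C\xi_C=(1+O(\rho))n/3$, by (11), and $X=(1+O(\rho))\mu$, by the proof of (R1). Hence $\xi_C=(1+O(\rho))/d$ for every triangle $C$.

W.o.p. every edge has $X_e\le n^{1+\kappa}p^2$, so $X_e/d=O(\rho)$ and $|\partial_e\varphi|=O(\rho X_e/d)$. Therefore $\mathcal E(\varphi)=O(n^{4\kappa}p\,\mu/d^2)$, which proves (19).

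We now transfer to $G(n,m)$. Let $G^{(i)}$ be the random graph process after $i$ edges. Let $B\sim\operatorname{Bin}(\binom n2,p)$ be independent of it, so that $G^{(B)}$ has the law of $G(n,p)$. Put $\delta_i=\varphi(G^{(i)})-\varphi(G^{(i-1)})$. Then
$$\mathbb E\delta_i^2=\frac1i\,\mathbb E\sum_{e\in G^{(i)}}(\partial_e\varphi)^2.$$

For fixed $K$, each $i$ with $|i-m|\le K\sqrt m$ has $\mathbb P(B=i)=\Omega_K(m^{-1/2})$. Over this window, $\sum_i\mathbb E\delta_i^2=O_K(\mathcal E(\varphi)/\sqrt m)$. By Cauchy–Schwarz, $\mathbb E(\sum_i|\delta_i|)^2=O_K(\mathcal E(\varphi))$. Since $B=m+O_{\mathbb P}(\sqrt m)$, (1) and (19) give
$$\varphi(G^{(m)})=\mathbb E\varphi(G(n,p))+o_{\mathbb P}(\sqrt\mu/d).$$

By the standard monotone comparison of the two models, $G(n,m)$ is covered w.h.p. Conditioning on $B=m$ multiplies the failure probability in Proposition 9 by $O(\sqrt m)$. When $d=O(\log n)$, this factor is $n^{2/3+o(1)}=o(n^{3/4})$. Otherwise that failure probability is $n^{-\omega(1)}$. So in $G(n,m)$,
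$$\log\Phi=\mathbb E\varphi(G(n,p))+X/d+o_{\mathbb P}(\sqrt\mu/d).$$

Finally, when $p\to0$ and $np\to\infty$, the triangle count in $G(n,m)$ satisfies $(X-\mathbb EX)/\sqrt\mu\xrightarrow{d}N(0,1)$, by a theorem of Janson [11]; see also [12, Chapter 6]. Theorem 4 follows. ∎

## References

1. B. Bollobás, *Random Graphs*, 2nd ed., Cambridge University Press, 2001.
2. F. Burghart, A. Heckel, M. Kaufmann, N. Müller, M. Pasch, Sharp thresholds for factors in random graphs, arXiv:2411.14138.
3. F. Burghart, M. Kaufmann, N. Müller, M. Pasch, The hitting time of nice factors, arXiv:2409.17764.
4. B. Cuckler, J. Kahn, Entropy bounds for perfect matchings and Hamiltonian cycles, *Combinatorica* 29 (2009).
5. A. Frieze, M. Karoński, *Introduction to Random Graphs*, Cambridge University Press, 2016.
6. P. Gao, Distributions of sparse spanning subgraphs in random graphs, arXiv:1105.5913.
7. R. Glebov, M. Krivelevich, On the number of Hamilton cycles in sparse random graphs, *SIAM J. Discrete Math.* 27 (2013).
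8. A. Heckel, Random triangles in random graphs, arXiv:1802.08472.
9. A. Heckel, M. Kaufmann, N. Müller, M. Pasch, The hitting time of clique factors, *Random Structures Algorithms* 65 (2024).
10. S. Janson, The numbers of spanning trees, Hamilton cycles and perfect matchings in a random graph, *Combin. Probab. Comput.* 3 (1994).
11. S. Janson, *Orthogonal decompositions and functional limit theorems for random graph statistics*, Mem. Amer. Math. Soc. 534 (1994).
12. S. Janson, T. Łuczak, A. Ruciński, *Random Graphs*, Wiley, 2000.
13. A. Johansson, J. Kahn, V. Vu, Factors in random graphs, *Random Structures Algorithms* 33 (2008).
14. J. Kahn, Asymptotics for Shamir's problem, *Adv. Math.* 422 (2023); Hitting times for Shamir's problem, *Trans. Amer. Math. Soc.* 375 (2022).
15. J. H. Kim, V. Vu, Concentration of multivariate polynomials and its applications, *Combinatorica* 20 (2000).
16. J. León, X. Liu, Hitting time for loose Hamilton cycles in the random hypergraph process, arXiv:2610.29894.
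17. Z. Luria, New bounds on the number of $n$-queens configurations, arXiv:1705.05225.
18. R. Morris, O. Riordan, Random cliques in random graphs revisited, arXiv:2504.00964.
19. J. Radhakrishnan, An entropy proof of Bregman's theorem, *J. Combin. Theory Ser. A* 77 (1997).
20. O. Riordan, Spanning subgraphs of random graphs, *Combin. Probab. Comput.* 9 (2000).
21. O. Riordan, Random cliques in random graphs and sharp thresholds for $F$-factors, arXiv:1802.01948.
22. J. Spencer, Counting extensions, *J. Combin. Theory Ser. A* 55 (1990).
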